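# Near-Optimal Distance Oracles in Linear Time under Edge Insertions

Claude

*Autonomous unpublished manuscript*

## Abstract

Thorup–Zwick distance oracles have stretch $2k-1$ and size $O(kn^{1+1/k})$, but their construction spends $n^{1/k}$ time per edge. The algorithms of Wulff-Nilsen [SODA 2012] and of Kadria and Roditty [ICALP 2026] remove this overhead by building an oracle on top of a spanner. The two stretches multiply, so in $\tilde O(m+n^{1+1/k})$ time they give stretch $\Theta(k^2)$.

We show that this loss can be almost entirely avoided, even when edges arrive one at a time, the graph cannot be stored, and queries are interleaved with insertions. For every fixed $\varepsilon>0$ and every $2\le k\le\log n$, we give a randomized incremental oracle for weighted graphs with stretch $O(k^{1+\varepsilon})$, query time $O(\log k)$, space $\tilde O(n^{1+1/k})$, and total update time $O(m\log k)+\tilde O(n^{1+1/k})$. For this space, the stretch is optimal up to $k^{O(\varepsilon)}$.

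Our main tool is an incremental vertex sparsifier. At a cost of $\tilde O(q^4)$ per vertex, it shrinks the vertex set by a factor of about $q^X$ and distorts distances by only $X^{1+\varepsilon}$.

## 1 Introduction

Thorup and Zwick [TZ05] showed how to preprocess a weighted undirected graph in $O(kmn^{1/k})$ expected time into an oracle with stretch $2k-1$, size $O(kn^{1+1/k})$ and query time $O(k)$. Under the Erdős girth conjecture, the size cannot be substantially reduced. They asked whether the construction can be made faster, and Baswana and Kavitha [BK10] brought it down to $\tilde O(n^2)$. Kadria and Roditty [KR26] formulated the goal of linear time.

**Problem 1.** *How small can $f(k)$ be if a $(2k-1)$-stretch oracle of size $\tilde O(n^{1+1/k})$ and query time $\tilde O(1)$ is to be built in $\tilde O(m+n^{1+f(k)})$ time?*

Wulff-Nilsen [Wul12] proved $f(k)=O(1/\sqrt k)$, and [KR26] improved the constant to $2\sqrt2$. The square root comes from running an oracle on a spanner.

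The same obstacle arises when the graph is revealed edge by edge. A spanner can be maintained in small space with very little work per edge [Bas08, Elk11], but it does not answer queries quickly. Partially dynamic oracles with nearly optimal stretch [Che18, ŁN22] spend at least $n^{1/k}$ time per edge, and the streaming construction of [DN19] makes many passes. Forster, Nazari and Probst Gutenberg [FNP23] handle insertions deterministically in polylogarithmic amortized time. Their stretch is polylogarithmic, and they note that its exponent leaves room for improvement. We study a question that combines these goals.

**Problem 2.** *What stretch can be maintained under $m$ edge insertions with $\tilde O(m+n^{1+1/k})$ total time, $\tilde O(n^{1+1/k})$ space and $\tilde O(1)$ query time?*

Known graphs of high girth force stretch $\Omega(\min\{k,\log n/\log\log n\})$, by the counting argument of [TZ05]. We nearly match this bound.

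**Theorem 1.** *Fix $0<\varepsilon\le1$, and let $2\le k\le\log n$ be an integer. Let an undirected graph with weights in $[1,W]$ be built by $m$ insertions chosen by an oblivious adversary. There is an oracle with query time $O(\log k)$, expected space $\tilde O(n^{1+1/k})$, and expected total update time*
$$O(m\log k)+\tilde O(n^{1+1/k}).$$
*It never underestimates a distance, and with high probability its stretch is $O(k^{1+\varepsilon})$ at all times.*

Here $\tilde O$ hides a power of $\log(nW)$ that depends on $\varepsilon$ but not on $k$. In particular, $k=\lfloor\log n\rfloor$ gives stretch $O(\log^{1+\varepsilon}n)$ in total time $O(m\log\log n)+\tilde O(n)$ and space $\tilde O(n)$.

Theorem 1 also gives $f(k)\le k^{-1+o(1)}$ in Problem 1, with a single pass over the edges.

**Theorem 2.** *For every $\varepsilon>0$ there is a constant $c_\varepsilon$ such that the following holds for every fixed $k\ge2$ and polynomially bounded weights. In one pass, with expected time $\tilde O(m+n^{1+c_\varepsilon/k^{1-\varepsilon}})$ and expected working space $\tilde O(n^{1+c_\varepsilon/k^{1-\varepsilon}})$, one can build an oracle of expected size $O(kn^{1+1/k})$ and query time $O(k)$ whose stretch is $2k-1$ with high probability.*

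We do not reach stretch $O(k)$ in Theorem 1, and we do not handle deletions or adaptive adversaries. Our constants grow quickly with $1/\varepsilon$, so Theorem 2 gives nothing new for small $k$.

Section 2 contains preliminaries and Section 3 an overview. Section 4 develops the sparsifier, and Section 5 derives both theorems. Appendix A compares the bounds with earlier ones.

## 2 Preliminaries

We write $|Q|$ for the length of a walk $Q$, and $B_F(z,r)$ for the closed ball of radius $r$ around $z$ in a graph $F$. Let $\Lambda=\lceil\log_2(nW)\rceil$, and let $\gamma$ be a sufficiently large absolute constant. We assume that $n$ is large, and "whp" means with probability $1-O(n^{-10})$. Dictionaries are hash tables with constant lookup time. Rounding to a power of two takes constant time.

Every auxiliary edge will be at least as long as the true distance between its endpoints, so edges other than loops have length at least $1$. We discard lengths above $(nW)^3$. This is harmless, since every length that our proofs need the algorithm to find is $O(k^2nW)$.

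To *cut a walk greedily* under a condition, start at its first vertex and take the longest prefix that satisfies the condition. This prefix, possibly empty, is a *piece*. The piece and the following edge form a *step*. Continue from the end of that edge. Every step except possibly the last violates the condition.

**Lemma 1 ([TZ05]).** *A $(2k-1)$-stretch oracle of size $O(kn^{1+1/k})$ and query time $O(k)$ can be built in $\tilde O(k(m+n)n^{1/k})$ expected time.*

Our basic primitive is a *search with cap $b$* in an incremental graph. Fix $\theta=\Lambda^{-O(1)}$. The *grid* consists of $0$ and the powers $(1+\theta)^i$, $i\ge0$, so it has $\tilde O(1)$ values. Let $\lceil t\rceil_\theta$ denote $t$ rounded up to the grid.

Each vertex $z$ has a list $L(z,t)$ for each grid value $t$. A list accepts every new label offered to it until it holds $b$ labels, at which point it is *full*. Labels are offered in two ways.

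- A *seed* $(a,z,t)$, which may arrive at any time, offers $a$ to $L(z,t)$.
- For every edge $zz'$ of length $\lambda$, every label of $L(z,t)$ is offered to $L(z',\lceil t+\lambda\rceil_\theta)$.

**Lemma 2.** *On $N$ vertices and $M$ edges, the search takes $\tilde O((M+N)b)$ total time, plus $O(1)$ per seed. At all times:*

1. *If $a\in L(z,t)$, there is a seed $(a,z_0,t_0)$ with $t_0+d(z_0,z)\le t$.*
2. *If $(a,z_0,t_0)$ is a seed and $Q$ is a walk with $h$ edges from $z_0$ to $z$, then for some $t\le(1+\theta)^h(t_0+|Q|)$ the list $L(z,t)$ contains $a$ or is full.*

*Proof.* Each entry is offered once along each incident edge, which gives the time bound. Item 1 follows by induction on the offers. For item 2, if a list contains $a$ or is full, then the same holds for every list to which its labels are offered. ∎

## 3 Overview

As in [ASZ20, FNP23], we maintain a sequence of smaller and smaller graphs. Suppose that we can spend $\mathrm{poly}(q)$ time per vertex. After shrinking the vertex set by a factor $q^X$, we can replace $q$ by $q^{\Omega(X)}$. Starting from $q=n^{\Theta(1/k)}$, about $\log_Xk$ stages exhaust the graph. Distortion $X^{1+\varepsilon}$ per stage therefore gives stretch $k^{1+O(\varepsilon)}$. The direct approach loses a factor $X$ in removing edges and another factor $X$ in removing vertices.

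Inside a stage we use a Thorup–Zwick hierarchy $A_0\supseteq\dots\supseteq A_X$ with sampling rate $1/q$. For each *class* $c$ we keep a graph $G_c$ on $A_{2c}$ of average degree about $q^c$. It is so small that we can search it with cap about $q^c$, and such a search passes $c$ levels of the hierarchy at once. The right measure of a walk in $G_c$ is therefore its length divided by $c$. The idea that a smaller vertex set affords a stronger search also underlies [RTZ05, Wul12, KR26].

The difficulty is that different parts of one path belong to different classes, and the classes may alternate arbitrarily often. Merging them one class at a time loses a constant factor each time, which is too much. Lemma 11, our main contribution, loses a constant factor only once per *band*, a long range of classes. It distinguishes two cases.

- **The walk is far from the sample that defines the band.** All its vertices then see essentially the same ball growth. One class suits the whole walk.
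- **The walk is close to that sample, but far from the sample of the next band.** Balls then grow slowly at some radius around each of its vertices. Each part can use its own radius, and all parts still land in the same graph $G_c$.

The algorithm never chooses between the cases. It maintains all the capped tables, and the analysis finds the required walks in them.

## 4 Tools

Throughout this section $X$ is a constant, and $q\ge\gamma\Lambda$ is an integer.

### 4.1 A local hopset

The next lemma adapts the hopset constructions of [Coh00, EN19, ŁN22], with a claiming rule similar to that of [FNP23]. It serves only walks in small balls, so a constant number of levels suffices.

**Lemma 3.** *Fix a constant $0<\eta\le1$. There is $\beta=\Lambda^{O(1)}$ with the following property. For any incremental graph $F$ with $N$ vertices and $M$ edges, we can maintain in $\tilde O((M+Nq)q)$ time an incremental supergraph $F^+$ with the same distances and $\tilde O(Nq)$ extra edges. If $Q$ is a walk in $F$ from $z$ and $|B_F(z,21|Q|)|<q^{X+1}$, then $F^+$ joins the ends of $Q$ by at most $\beta$ edges of total length at most $(1+\eta)|Q|$.*

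*Proof.* We use scales $r=2^\sigma$ for $0\le\sigma\le O(\Lambda)$. Choose $\xi=\Theta(\eta/\Lambda)$ with $(1+\xi)^{\sigma+1}\le1+\eta$ at all scales. Put $Y=X+1$, $R=\lceil40\cdot2^Y/\xi\rceil$ and $\beta=(3R)^Y$. Choose $\theta$ with $(1+\theta)^{2\beta+1}\le1+\xi/2$.

*Construction.* Let $F_\sigma$ consist of $F$ and the edges created at scales below $\sigma$. At scale $\sigma$, for $0\le s<Y$, put
$$\ell_s=rR^{s-Y+1},\qquad \rho_0=0,\qquad \rho_{s+1}=2(\rho_s+2\ell_s).$$
By induction, $\rho_{s+1}\le5\ell_s$.

Every label is located at a vertex. A vertex $z$ may acquire one level-$s$ label $\pi_s(z)$, and $\pi_0(z)=z$. For each $s<Y$, run a search with cap $q$ in $F_\sigma$, with seeds $(\pi_s(z),z,0)$ and grid values at most $2\ell_s$. The first time a list of $z$ in this search becomes full, define $\pi_{s+1}(z)$ as follows.

- If a label in the list has already been claimed, take the label that claimed it.
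- Otherwise create a new label at $z$, which claims all $q$ labels in the list.

By induction, $\pi_s(z)$ is within distance $\rho_s$ of $z$. Moreover, through its chain of claims, each level-$s$ label owns $q^s$ vertices within distance $\rho_s$, and different level-$s$ labels own disjoint sets.

For $s<Y$, add an edge of length $\rho_s$ from $z$ to $\pi_s(z)$. Also add an edge of length $\rho_s+t$ from $z$ to each label of $L(z,t)$ in search $s$. These edges preserve distances, and Lemma 2 gives the time bound.

*Analysis.* Consider the scales $r<2|Q|$. No vertex of $Q$ has a level-$Y$ label, since it would then have $q^Y$ vertices within distance $10r$.

We prove by induction on $\sigma$ that each subwalk $P$ of $Q$ with $|P|\le r$ has a substitute in $F_{\sigma+1}$ with at most $\beta$ edges and length at most $(1+\xi)^{\sigma+1}|P|$.

Such a subwalk consists of one edge and two parts of length at most $r/2$, which are empty if $\sigma=0$. It therefore has a substitute with at most $2\beta+1$ edges in $F_\sigma$. Including grid rounding, this substitute has length at most $g|P|$, where $g=(1+\xi)^\sigma(1+\xi/2)\le2$.

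We claim that if $|P|\le\ell_s$ and no vertex of $P$ has a level-$(s+1)$ label, then $P$ has a substitute with at most $(3R)^s$ edges and length at most
$$g|P|+10(2^s-1)\ell_s/R.$$
Let $z$ and $z'$ be the first and last vertices of $P$ with level-$s$ labels, if there are any. No list of $z'$ in search $s$ is full. By Lemma 2, the part between them can be replaced by $z,\pi_s(z),z'$, with additive error $2\rho_s\le10\ell_s/R$. For $s=0$ this is a single edge with no additive error.

For $s>0$, the rest of $P$ splits into at most $R+2$ single edges and at most $R+2$ pieces of length at most $\ell_{s-1}$ without level-$s$ labels. Applying the claim for $s-1$ to the pieces proves it for $s$.

For $s=Y-1$ and $|P|>r/2$, the additive error is at most $\xi|P|/4$. Shorter subwalks are covered by the previous scale. This completes the induction. ∎

### 4.2 Filtering the edges

Let $H$ be an incremental graph on a set $U$ of $N$ vertices. Sample $U=Z_0\supseteq\dots\supseteq Z_X$, keeping each vertex with probability $1/q$ at each level. The following is a truncated online form of the Baswana–Sen clustering [BS07, Bas08, Elk11].

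**Lemma 4.** *In $O(X)$ expected time per insertion, we can maintain a graph $K$ on $U$ with $\tilde O(Nq^2)$ edges, while forwarding at most one edge inside $Z_X$ per insertion, so that the following hold.*

1. *No edge of $K$ and no forwarded edge underestimates $d_H$.*
2. *Each edge $e$ of $K$ has a cost $\kappa(e)$. For some $s<X$, it has length $(s+1)\kappa(e)$ and an endpoint in $Z_s$.*
3. *Whp, for each edge $zz'$ of $H$ of length $\lambda$, one of the following holds. Either $K$ has a $z$–$z'$ walk of cost at most $4\lambda$, or $K$ joins $z$ and $z'$, at cost at most $2\lambda$ each, to the ends of a forwarded edge of length at most $(4X+2)\lambda$.*

*Proof.* Round $\lambda$ up to a power of two $w$, and treat each $w$ separately. Each vertex $z$ has lists $L_s(z)\subseteq Z_s$ of capacity $q^2$, for $s<X$. Put $c_0(z)=z$. When $L_s(z)$ becomes full, let $c_{s+1}(z)$ be one of its members in $Z_{s+1}$.

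To insert $zz'$, do the following for $s=0,1,\dots,X-1$. Offer $c_s(z)$ to $L_s(z')$, and $c_s(z')$ to $L_s(z)$. Stop if either now belongs to the list it was offered to. Otherwise both lists are full, and we continue.

If we never stop, forward an edge $c_X(z)c_X(z')$ of length $(2X+1)w$. If a required center does not exist, discard the inserted edge. Each $a\in L_s(z)$ with $a\ne z$ gives an edge $za$ of $K$ with cost $w$ and length $(s+1)w$.

By induction $d_H(z,c_s(z))\le sw$, which proves item 1. Item 2 holds by construction. The level-$s$ lists are independent of the coins that select $Z_{s+1}$, so a full list misses $Z_{s+1}$ with probability at most $e^{-q}$. Thus whp no edge is discarded.

If we stop because $c_s(z)\in L_s(z')$, the walk $z,c_s(z),z'$ has cost at most $2w$. The other stopping case is symmetric. If we never stop, the edges $zc_X(z)$ and $z'c_X(z')$ give item 3. ∎

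The cost $\kappa(Q)$ of a walk in $K$ is the sum of the costs of its edges. Note that $|Q|\le X\kappa(Q)$.

Let $A_0=U$. Let $A_{s+1}$ be the union of $Z_{s+1}$ and a fresh sample of $A_s$ with rate $1/q$. Then $\mathbb E|A_s|\le(s+1)Nq^{-s}$.

**For the rest of Section 4, distances are measured in the current graph $K$.** Put $h_s(z)=d_K(z,A_s)$. We constantly use the inequality $h_s(z)\le h_s(z')+d_K(z,z')$.

**Lemma 5.** *Whp, at all times and for all $z,t,s,c$ with $s+c\le X$: if $B_K(z,t)$ contains $q^{c+1}$ vertices of $A_s$, then $h_{s+c}(z)\le t$.*

*Proof.* Condition on the history of $K$ and on $A_s$. Each of the $q^{c+1}$ vertices of $A_s$ nearest to $z$ survives the next $c$ fresh samples independently with probability $q^{-c}$. All of them fail with probability at most $e^{-q}$. Take a union bound over $z,s,c$ and the $O(n^2\Lambda)$ versions of $K$. ∎

In all stretch arguments we assume the events of Lemmas 4 and 5. Taking $s=0$ and $c=X$ gives a fact that we use twice. If the distances of $F$ dominate those of $K$, then Lemma 3 applies to every walk $Q$ from $z$ with
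$$21|Q|<h_X(z).\tag{1}$$

### 4.3 An incremental vertex sparsifier

Fix $0<\delta\le1/4$. Let $y=\lceil500^{1/\delta}\rceil$, and let $x$ be a power of $y$ with $x^\delta\ge\gamma y$. Put
$$\Gamma_0=101^{2x},\quad\Gamma_1=4\Gamma_0,\quad\Gamma_2=2x^2\Gamma_1,\quad\Gamma_3=x^{4/\delta}\Gamma_2,\quad\Pi_j=x\Gamma_0\Gamma_3\cdot x^{2\delta j}.$$
Last, choose $J$ sufficiently large in terms of $\delta$, and put
$$C=x^J,\qquad X=2C,\qquad \eta=X^{-4}.$$
The *classes* are $1,y,y^2,\dots,C$. **In bounds on lengths in this subsection, $O(\cdot)$ hides only absolute constants.**

#### The construction

For each class $c$ we maintain a graph $G_c$. We set $G_1=K$. For $c>1$ the vertex set of $G_c$ is $A_{2c}$. For $c<C$ we also maintain $G_c^+$, using Lemma 3 with error $\eta/10$. After each insertion, we apply the following rules until nothing changes.

1. **Pivots.** For every $s\le X$, run a search with cap $1$ in $K^+$, with seeds $(a,a,0)$ for $a\in A_s$. An entry $p\in L(z,t)$ is a level-$s$ *pivot edge* $(z,p,t)$. The shortest one at $z$ is denoted $(z,p_s(z),\tilde h_s(z))$. If there is none, $\tilde h_s(z)=\infty$.

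2. **Class searches.** For every class $c<C$ and every $s\le X$, run a search with cap $q^{c+1}$ in $G_c^+$. Each level-$s$ pivot edge $(a,p,t)$ with $a\in V(G_c)$ gives a seed $(p,a,t)$.

3. **Recording.** The following edges are *recorded*: all pivot edges, all edges of $G_c$ for $c<C$, a loop of length $0$ at each vertex, and an edge $(z,w,t)$ for each entry $w\in L(z,t)$ of a class search.

4. **Projection.** Every recorded edge $(z,z',\lambda)$ and every two pivot edges $(z,a,t)$ and $(z',a',t')$ generate a *projected edge* $(a,a',\lceil t+\lambda+t'\rceil_\theta)$.

5. **Selection.** Let $1<c<C$. For each $a\in A_{2c}$, level $s\ge2c$ and grid value $\lambda$, the graph $G_c$ keeps the first $q^{c+1}$ projected edges of length $\lambda$ from $a$ to distinct vertices of $A_s$. The graph $G_C$ receives all projected edges inside $A_X$.

The output $H'$ consists of $G_C$ and the forwarded edges. Its edges are emitted and not stored. By induction, no recorded or projected edge underestimates $d_K$.

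Write $a_1(u)=u$, and $a_c(u)=p_{2c}(u)$ for $c>1$. The query $\mathtt{Local}(u,v)$ examines, for all classes $c<C$ and levels $s$, the walk
$$u,\ a_c(u),\ p_s(a_c(u)),\ a_c(v),\ v.$$
It looks up the shortest copy of the third edge in the class-$c$ lists of $a_c(v)$. The other edges are pivot edges or loops. It returns the least length found, or $\infty$ if there is none. This takes $O(X^2)$ time.

**Lemma 6.** *On $M$ insertions, the expected time is $O(XM)+\tilde O(Nq^4)$ and the expected space is $\tilde O(Nq^4)$. In expectation, at most $M+\tilde O(Nq^4)$ edges are emitted.*

*Proof.* The rules feed each other, but every list is capped, so the order of events does not affect the following bounds.

The graph $K^+$ has $\tilde O(Nq^2)$ edges, and its searches have cap at most $q^2$. For $1<c<C$, the graph $G_c^+$ has $\tilde O(|A_{2c}|q^{c+1})$ edges. Maintaining and searching it costs $\tilde O(|A_{2c}|q^{2c+2})$, which is $\tilde O(Nq^2)$ in expectation. Each vertex has $\tilde O(1)$ pivot edges of its own over all time, so each recorded edge is projected $\tilde O(1)$ times. Lemma 4 accounts for the rest. ∎

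#### Moving a walk between classes

To *project a recorded edge $zz'$ to levels $s,s'$* means to use the current pivots $p_s(z)$ and $p_{s'}(z')$. Note that $p_s(z)=z$ when $z\in A_s$. In particular, $p_0(z)=z$.

**Lemma 7.** *For sufficiently small $\theta=\Lambda^{-O(1)}$, the following hold.*

1. *$\tilde h_s(z)\le(1+\eta/4)h_s(z)$.*
2. *Projecting $(z,z',\lambda)$ to levels $s,s'$ gives length at most $(1+\eta)(h_s(z)+\lambda+h_{s'}(z'))$.*
3. *Let $1<c<C$ and $2c\le s\le X-c$. Every projected edge from $a\in A_{2c}$ to $A_s$ of length less than $h_{s+c}(a)$ is in $G_c$.*

*Proof.* Cut a shortest path from $z$ to $A_s$ greedily, allowing a piece that starts at $w$ to have length $h_s(w)/22$. The remaining distance decreases geometrically, so there are $O(\Lambda)$ steps. Each piece satisfies (1). Hence $K^+$ has a walk from $z$ to $A_s$ with $O(\beta\Lambda)$ edges and length at most $(1+\eta/10)h_s(z)$. Lemma 2 gives item 1, and item 2 follows.

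For item 3, Lemma 5 shows that the relevant quota in rule 5 is not filled now. It was therefore not filled when the edge was generated. ∎

The next lemma turns a walk with any number of edges into two recorded edges, provided there is a gap in the hierarchy.

**Lemma 8.** *Suppose $G_c$, with $c<C$, has an $a$–$a'$ walk of length at most $\ell$, where $\ell>0$. Suppose that $1\le e\le c$, $s+e\le X$, and*
$$h_s(a)\le X^3\ell,\qquad h_{s+e}(a)>h_s(a)+25\ell.$$
*Then $w=p_s(a)$ is joined to $a$ by a pivot edge and to $a'$ by an entry of a class-$c$ search. Both have length at most $h_s(a)+2\ell$.*

*Proof.* Lemma 7 bounds the pivot edge. The walk satisfies (1), since $h_X(a)>25\ell$. By Lemmas 2, 3 and 7, there is
$$t\le(1+\eta)(h_s(a)+\ell)\le h_s(a)+2\ell$$
such that the list $L(a',t)$ of search $(c,s)$ contains $w$ or is full. If it were full, Lemma 5 would give $h_{s+e}(a')\le t$. Then $h_{s+e}(a)\le h_s(a)+3\ell$, a contradiction. ∎

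A *$c$-route* from $u$ to $v$ is a walk in $G_c$ from $a_c(u)$ to $a_c(v)$, extended by the two pivot edges to $u$ and $v$ when $c>1$. Its length includes these two edges. We first show that every route can be moved to the top class.

**Lemma 9.** *If there is a $c$-route of length $\ell$ from $u$ to $v$, then there is a $C$-route of length $O(\ell C/c+h_X(u))$.*

*Proof.* Assume $c<C$ and $h_X(u)<\infty$. Projecting to levels $X,X$ gives the following fact.

> $(\ast)$ If $O(1)$ recorded edges of total length $\lambda$ join $z$ to $z'$, then $G_C$ joins $p_X(z)$ to $p_X(z')$ within length $O(\lambda+h_X(z))$.

Cut the $G_c$ part of the route greedily, allowing a piece that starts at $a$ to have length $\ell_a=h_X(a)c/(100X)$. For a nonempty piece, one of the levels $s=0,c,\dots,X-c$ has $h_{s+c}(a)-h_s(a)\ge100\ell_a$. Also $h_s(a)\le h_X(a)\le X^3\ell_a$. Lemma 8 replaces the piece by two recorded edges of length $O(h_X(a))$.

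The edge following the piece is recorded too. By $(\ast)$, the step contributes $O(h_X(a))$ plus a constant times its own length.

For each step but the last, $h_X(a)$ is at most $100X/c$ times the length of the step. For the last step, $h_X(a)\le h_X(u)+\ell$. Sum these bounds, apply $(\ast)$ to the two end edges, and add the level-$X$ pivot edges of $u$ and $v$. ∎

For an intermediate class $b$, the projected edges must also survive selection. For $1<b<C$, a *$b$-plateau at $z$* is a pair $(\rho,s)$ with $\rho>0$ and $2b\le s\le X-b$ such that
$$h_{2b}(z)\le\rho,\qquad h_s(z)\le X\rho,\qquad h_{s+b}(z)>h_s(z)+100\rho.$$

**Lemma 10.** *Let $(\rho,s)$ be a $b$-plateau at $z$, and let $u,v$ be within distance $\rho$ of $z$. Suppose they are joined by a recorded edge of length at most $\rho$, or by a $c$-route with $c<C$ of length at most $\rho\min\{1,c/b\}$. Then $G_b$ joins $a_b(u)$ to $a_b(v)$ within length $O(h_s(z)+\rho)$.*

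*Proof.* Put $R=h_s(z)$. If a vertex $t$ is within distance $2\rho$ of $z$, then $h_{2b}(t)\le3\rho$, so $a_b(t)$ is within distance $6\rho$ of $z$. Thus $h_{s+b}(a_b(t))>R+94\rho$. By Lemma 7, every projected edge from $a_b(t)$ to $A_s$ of length at most $R+94\rho$ belongs to $G_b$.

Consider a recorded edge $tt'$ of length at most $\rho$, with both ends within distance $2\rho$ of $z$. Project the loop at $t$ to levels $2b,s$, and project $tt'$ to levels $s,2b$. This gives the walk $a_b(t),p_s(t),a_b(t')$. Its edges have length at most $R+7\rho$, so it lies in $G_b$. This settles the case of a single edge, and also handles the two end edges of a route.

It remains to handle the $G_c$ part of a route, from $a$ to $a'$. Both are within distance $2\rho$ of $z$. Put $e=\min\{c,b\}$ and $\ell=\rho e/b$.

Since $h_{s+b}(a)-h_s(a)>96\rho$, one of the $b/e$ levels $s'=s,s+e,\dots,s+b-e$ satisfies $h_{s'+e}(a)>h_{s'}(a)+25\ell$. For the first such level,
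$$h_{s'}(a)\le R+27\rho\le X^3\ell.$$
Lemma 8 gives a vertex $w\in A_{s'}\subseteq A_s$ and recorded edges $aw$ and $a'w$ of length at most $R+29\rho$. Project both to levels $2b,0$. The resulting edges have length at most $R+33\rho$, so $a_b(a),w,a_b(a')$ is a walk in $G_b$. ∎

#### The main lemma

Put $\nu_j(z)=h_{2x^j}(z)$ for $0\le j\le J$. A walk $Q$ in $K$ from $u$ is *$j$-light* if $|Q|\le\nu_j(u)/\Gamma_1$. Its *index* is the least such $j$. A nonempty $j$-light walk avoids $A_{2x^j}$, so Lemma 4 gives
$$|Q|\le2x^j\kappa(Q).\tag{2}$$
For a walk of index $j$, define
$$\varphi_j(c)=\max\{1,c/x^j\},\qquad \Phi_Q(c)=\Pi_j\,\kappa(Q)\,c\,\varphi_j(c)^\delta.$$
Since $\varphi_i(c)\le x^{j-i}\varphi_j(c)$, we have
$$\Pi_i\varphi_i(c)^\delta\le\Pi_j\varphi_j(c)^\delta\qquad\text{for }i\le j.\tag{3}$$

**Lemma 11.** *Let $Q$ be a nonempty walk in $K$ from $u$ to $v$ of index $j\le J$. There is a class $c$ such that:*

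- *(a) there is a $c$-route from $u$ to $v$ of length at most $\Phi_Q(c)$;*
- *(b) every class $c'$ with $x^j<c'\le c$ satisfies*
$$h_{2c'}(u)\le\min\{\Phi_Q(c'),\ \Gamma_2|Q|\varphi_j(c')^2\}.$$

*Proof.* We use induction on $j$. For $j\le1$, take $c=1$ and use $Q$ itself, by (2).

Let $j\ge2$, and put $b_0=x^{j-1}$ and $\nu=\nu_{j-1}(u)$. Since $Q$ is not $(j-1)$-light, $\nu<\Gamma_1|Q|$. Empty pieces below need no treatment.

**Case 1: $\nu\ge2|Q|$.**

*Choosing the class.* For classes $c\ge b_0$, put $r(c)=\nu(c/b_0)^{1+\delta}$. Let $b$ be the largest class such that
$$h_{2c'}(u)\le2r(c')\quad\text{for every class }c'\in[b_0,b].\tag{4}$$
The class $b_0$ has this property, so $b\ge b_0$.

*Cutting the walk.* Cut $Q$ greedily into pieces $Q'$ satisfying
$$|Q'|\le\nu/(2\Gamma_1),\qquad \Pi_{j-1}b_0\,\kappa(Q')\le\nu.$$
Using $\nu<\Gamma_1|Q|$, (2) and $\Pi_0\ge6x\Gamma_1$, the number of steps is at most
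$$1+\frac{2\Gamma_1|Q|}{\nu}+\frac{\Pi_{j-1}b_0\kappa(Q)}{\nu}\ \le\ T:=\frac{2\Pi_{j-1}b_0\kappa(Q)}{\nu}.$$
All vertices $z$ of $Q$ have $\nu_{j-1}(z)\ge\nu/2$, so every piece has index at most $j-1$. By (3), for every class $c$,
$$\Phi_{Q'}(c)\le\nu\,(c/b_0)\,\varphi_{j-1}(c)^\delta.$$

Let $c$ be the class that induction provides for a piece. If $c>b$, then (b) for that piece gives $h_{2yb}(u)\le|Q|+r(yb)\le2r(yb)$, contrary to the choice of $b$. Hence $c\le b$, and the piece has a $c$-route of length at most $r(b)c/b$.

*Moving the steps into $G_b$.* If $b=C$, then Lemma 9, fact $(\ast)$ and (4) turn each step into a walk in $G_C$ of length $O(r(C))$.

If $b<C$, put $\rho=2r(b)$. By the choice of $b$,
$$h_{2b}(u)\le\rho,\qquad h_{2yb}(u)>y^{1+\delta}\rho\ge500y\rho.$$
So one of the levels $s=2b,3b,\dots,2yb-b$ has $h_{s+b}(u)>h_s(u)+100\rho$. The first such level has $h_s(u)\le201y\rho\le X\rho$, and thus $(\rho,s)$ is a $b$-plateau at $u$. Lemma 10 turns each piece and each single edge into a walk in $G_b$ of length $O(y\,r(b))$.

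In both situations consecutive walks meet at the vertices $a_b(z)$, where $z$ is a cut point. We obtain a $b$-route of length $O(yT\,r(b))$.

For every class $c\ge b_0$,
$$T\,r(c)=2\Pi_{j-1}\kappa(Q)\,c\,(c/b_0)^\delta\le2x^{-\delta}\Phi_Q(c).$$
Since $x^\delta\ge\gamma y$, this proves (a) with class $b$. Together with (4) and $T\ge1$, it also proves the first bound in (b). The second follows from (4) and $2r(c')\le2\Gamma_1|Q|(x\varphi_j(c'))^2$.

**Case 2: $\nu<2|Q|$.** We construct a route of class $b=b_0$, so (b) is vacuous. Every vertex $z$ of $Q$ satisfies
$$h_{2b}(z)<3|Q|,\qquad h_{2xb}(z)\ge(\Gamma_1-1)|Q|>3\Gamma_0|Q|.$$

*Finding plateaus.* Let $\rho_0>0$ satisfy $h_{2b}(z)\le\rho_0\le3|Q|$. As $s$ runs through $2b,3b,\dots,2xb$, the quantity $\max\{\rho_0,h_s(z)\}$ grows by a factor of more than $101^{2x}$. Let $s$ be the first level after which it grows by a factor of more than $101$, and let $\rho$ be its value at $s$. Then $(\rho,s)$ is a $b$-plateau at $z$, and
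$$\rho_0\le\rho\le\Gamma_0\rho_0,\qquad h_s(z)\le\rho<h_{2xb}(z).\tag{5}$$

*Cutting the walk.* Let $z$ be the current vertex. If $h_{2b}(z)=0$, take the next edge $e$ alone, with the plateau for $\rho_0=|e|$. By Lemma 10 it contributes $O(\Gamma_0|e|)$.

Otherwise use the plateau for $\rho_0=h_{2b}(z)$, and take the longest piece $Q'$ with
$$|Q'|\le\rho_0/\Gamma_3,\qquad \Pi_{j-1}b\,\kappa(Q')\le\rho.$$
The piece has index $i\le j-1$. Let $c$ be the class that induction provides for it.

*Checking that Lemma 10 applies.* If $c\le b$, then (3) gives $\Phi_{Q'}(c)\le\rho c/b$, as required.

If $c>b$, put $c'=\min\{c,xb\}$ and $\varphi=c'/x^i$. By (b) for the piece,
$$\rho_0\le h_{2c'}(z)\le\Gamma_2|Q'|\varphi^2\le\rho_0\varphi^2x^{-4/\delta}.$$
Thus $\varphi^\delta\ge x^2$. Since $\Pi_i=\Pi_0(c'/\varphi)^{2\delta}\le\Pi_{j-1}x^{2\delta}\varphi^{-2\delta}$, it follows that
$$\Phi_{Q'}(c')\le\Pi_{j-1}b\,\kappa(Q')\,x^{1+2\delta}\varphi^{-\delta}\le\rho.$$
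Using (b) again, $h_{2c'}(z)\le\rho$. By (5), $c'\ne xb$. Therefore $c=c'<C$, and the route has length at most $\rho$, as required.

So the piece contributes a walk in $G_b$ of length $O(\rho)$.

*Summing.* Let $e$ be the edge following the piece. If $|e|\le\rho/2$, the same plateau handles it with length $O(\rho)$. Otherwise, let $z'$ be its first endpoint. Use the plateau at $z'$ for the starting radius $\max\{|e|,h_{2b}(z')\}$, which is at most $4|e|$ and at most $3|Q|$. This gives length $O(\Gamma_0|e|)$.

For every step $Q'e$ but the last, maximality and (5) give
$$\rho\le\Gamma_0\Gamma_3|Q'e|+\Pi_{j-1}b\,\kappa(Q'e).$$
For the last step, $\rho\le3\Gamma_0|Q|$. The two end pivot edges have length $O(|Q|)$. By (2), the whole $b$-route has length
$$O\big(\Gamma_0\Gamma_3|Q|+\Pi_{j-1}b\,\kappa(Q)\big)=O\big(\Pi_{j-1}b\,\kappa(Q)\big).$$
This is at most $\Phi_Q(b)$, because $\Pi_j/\Pi_{j-1}\ge\gamma$. ∎

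We can now state the guarantee of one stage.

**Theorem 3.** *The construction has the resource bounds of Lemma 6, and $\mathbb E|A_X|\le(X+1)Nq^{-X}$. For $u,v\in U$, the value*
$$\min\big\{\mathtt{Local}(u,v),\ \tilde h_X(u)+d_{H'}(p_X(u),p_X(v))+\tilde h_X(v)\big\}$$
*is always at least $d_H(u,v)$. Whp it is at most $X^{1+3\delta}d_H(u,v)$, for all pairs and at all times.*

*Proof.* The lower bound holds because no edge underestimates $d_H$.

For the upper bound, first let $P$ be a nonempty walk in $K$ from $u$ to $v$. Put $\Pi=\Pi_J$ and $D=100X\Pi\kappa(P)$. By Lemma 11 and (3), every nonempty $J$-light walk $Q$ has, for some class $c$, a $c$-route of length at most $\Pi\kappa(Q)c$.

*Suppose $h_X(u)>D$.* Then $P$ is $J$-light, so it has a $c$-route of length at most $\ell=\Pi\kappa(P)c$. We have $c<C$, since otherwise $h_X(u)\le\ell\le D$.

Let $a=a_c(u)$. Then $h_X(a)>D-\ell>25\ell X/c$. So there is a first multiple $s$ of $c$ with $h_{s+c}(a)>h_s(a)+25\ell$, and it has $h_s(a)\le25\ell X/c=D/4$. Lemma 8 gives $\mathtt{Local}(u,v)=O(D)$.

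*Suppose $h_X(u)\le D$.* Cut $P$ greedily into $J$-light pieces. By Lemma 9 and fact $(\ast)$, a step $Qe$ starting at $z$ gives a walk in $G_C$ of length $O(X\Pi\kappa(Qe)+h_X(z))$.

For each step but the last, $h_X(z)<\Gamma_1|Qe|\le\Gamma_1X\kappa(Qe)$. For the last, $h_X(z)\le D+|P|$. Hence there is a $C$-route from $u$ to $v$ of length $O(D)$. This second case always applies when an end of $P$ lies in $A_X$.

Now replace the edges of a shortest $u$–$v$ path in $H$ as in Lemma 4. This yields walks in $K$ of total cost at most $4d_H(u,v)$, separated by forwarded edges of total length $O(Xd_H(u,v))$.

If there is no forwarded edge, apply the two cases above to the single walk. Otherwise each walk has an end in $A_X$, and their $C$-routes concatenate with the forwarded edges. In both situations the distortion is $O(X\Pi_J)=O(\Pi_0X^{1+2\delta})$. Since $\Pi_0$ does not depend on $J$, this is at most $X^{1+3\delta}$ for large $J$. ∎

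## 5 Faster constructions for weighted graphs

### 5.1 The incremental oracle

*Proof of Theorem 1.* Take $\delta=\varepsilon/4$, and put $\alpha=X^{1+3\delta}$ and $g=\lfloor X/5\rfloor$. For large $J$ we have $\alpha\le g^{1+\varepsilon}$. Let $I$ be the least integer with $g^I\ge4k$, and put
$$q_0=\lceil n^{1/(4k)}+\gamma\Lambda\rceil,\qquad q_{i+1}=q_i^{\,g}.$$

*Construction.* Let $H_0$ be the input graph. For $i=0,\dots,I$, run the sparsifier on $H_i$ with parameter $q_i$ and fresh coins, and call its output $H_{i+1}$. The input of each stage is independent of that stage's coins, so Theorem 3 applies.

*Time and space.* Let $N_i=|V(H_i)|$. Then
$$\mathbb E[N_{i+1}]\,q_{i+1}^4\le(X+1)\,\mathbb E[N_i]\,q_i^{-X/5}\le\mathbb E[N_i].\tag{6}$$
So $\mathbb E[N_i]q_i^4=\tilde O(n^{1+1/k})$ for every $i$. By Lemma 6, each stage receives $m+\tilde O(n^{1+1/k})$ insertions in expectation. There are $O(\log k)$ stages, and the stated bounds follow.

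*Query.* At stage $i$, return the smaller of $\mathtt{Local}(u,v)$ and
$$\tilde h_X(u)+\mathtt{Query}_{i+1}(p_X(u),p_X(v))+\tilde h_X(v).$$
Omit the second value at stage $I$, or if a pivot is missing. The query takes $O(\log k)$ time and never underestimates.

*Stretch.* Since $q_I\ge n$, the set $A_X$ of stage $I$ is empty whp. By Theorem 3 and downward induction on $i$, the stretch is at most
$$\alpha^{I+1}\le\alpha^2(g^{I-1})^{1+\varepsilon}\le\alpha^2(4k)^{1+\varepsilon}.\qquad∎$$

### 5.2 Stretch $2k-1$ in one pass

We combine Theorem 1 with the light-edge decomposition used in [BK10, Wul12, KR26].

*Proof of Theorem 2.* We may assume $\varepsilon\le1$. Let $k'\ge2$ be the largest integer for which the stretch bound $\sigma$ of Theorem 1 satisfies $3\sigma+2\le2k-1$. If there is none, then $k$ is bounded in terms of $\varepsilon$. In that case store the graph and use Lemma 1, taking $c_\varepsilon$ large. Otherwise $k'=\Omega(k^{1-\varepsilon})$.

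*Construction.* During the pass, run Theorem 1 with parameter $k'$. Also keep, at each vertex, its lightest edges to $\lceil\gamma n^{1/k'}\ln n\rceil$ distinct neighbors. Let $G'$ be the union of the kept edges.

After the pass, build the oracle of Lemma 1 on $G'$. Sample a vertex set $S$ with rate $n^{-1/k'}$. For every $u$, compute its nearest vertex $p(u)\in S$ in $G'$ and the distance $h(u)$ to it. The expected time is $\tilde O(m+n^{1+1/k'+1/k})$, and the working space is bounded by the second term.

*Stretch.* A query returns the smaller of the estimate in $G'$ and $h(u)+\hat d(p(u),p(v))+h(v)$, where $\hat d$ is the estimate of Theorem 1.

Let $P$ be a shortest $u$–$v$ path, of length $d$. If $P\subseteq G'$, the first estimate is at most $(2k-1)d$. Otherwise let $zz'$ be the first edge of $P$ missing from $G'$. The vertex $z$ kept its full quota of edges, none heavier than $zz'$, and whp one of them leads to $S$. Thus $h(u)\le d$, and symmetrically $h(v)\le d$. The second estimate is then at most $2d+3\sigma d\le(2k-1)d$.

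*Size.* We need $\hat d$ only on $S\times S$. From stage $0$, retain the following:

- the current pivots, of size $O(n)$;
- the class-$1$ lists of the vertices of $S$, of expected size $\tilde O(n^{1-1/k'}q_0^2)$;
- the lists of the classes $c\ge y$, of expected size $\tilde O(nq_0^{1-y})$.

By (6), all later stages have expected size $\tilde O(nq_0^{-X/5})$. Since $k$ is fixed, $q_0=\Theta(n^{1/(4k')})$, so each of these terms is $O(n)$. The oracle on $G'$ therefore determines the size and the query time. ∎

## References

- **[ASZ20]** A. Andoni, C. Stein, P. Zhong. Parallel approximate undirected shortest paths via low hop emulators. STOC 2020.
- **[Bas08]** S. Baswana. Streaming algorithm for graph spanners: single pass and constant processing time per edge. Inf. Process. Lett., 2008.
- **[BK10]** S. Baswana, T. Kavitha. Faster algorithms for all-pairs approximate shortest paths in undirected graphs. SIAM J. Comput., 2010.
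- **[BS07]** S. Baswana, S. Sen. A simple and linear time randomized algorithm for computing sparse spanners in weighted graphs. Random Struct. Algorithms, 2007.
- **[Che18]** S. Chechik. Near-optimal approximate decremental all pairs shortest paths. FOCS 2018.
- **[Coh00]** E. Cohen. Polylog-time and near-linear work approximation scheme for undirected shortest paths. J. ACM, 2000.
- **[DN19]** M. Dinitz, Y. Nazari. Massively parallel approximate distance sketches. OPODIS 2019. arXiv:1810.09027.
- **[Elk11]** M. Elkin. Streaming and fully dynamic centralized algorithms for constructing and maintaining sparse spanners. ACM Trans. Algorithms, 2011.
- **[EN19]** M. Elkin, O. Neiman. Hopsets with constant hopbound, and applications to approximate shortest paths. SIAM J. Comput., 2019.
- **[FNP23]** S. Forster, Y. Nazari, M. Probst Gutenberg. Deterministic incremental APSP with polylogarithmic update time and stretch. STOC 2023. arXiv:2211.04217.
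- **[KR26]** A. Kadria, L. Roditty. Faster algorithms for $(2k-1)$-stretch distance oracles. ICALP 2026. arXiv:2507.06721.
- **[ŁN22]** J. Łącki, Y. Nazari. Near-optimal decremental hopsets with applications. ICALP 2022. arXiv:2009.08416.
- **[RTZ05]** L. Roditty, M. Thorup, U. Zwick. Deterministic constructions of approximate distance oracles and spanners. ICALP 2005.
- **[TZ05]** M. Thorup, U. Zwick. Approximate distance oracles. J. ACM, 2005.
- **[Wul12]** C. Wulff-Nilsen. Approximate distance oracles with improved preprocessing time. SODA 2012.

## A Comparison with previous results

The parameter $k$ is fixed in the first five rows.

| Setting | Stretch | Total time | Reference |
|---|---|---|---|
| Static | $2k-1$ | $O(kmn^{1/k})$ | [TZ05] |
| Static | $2k-1$ | $\tilde O(m+n^{1+O(1/\sqrt k)})$ | [Wul12, KR26] |
| **One pass** | $2k-1$ | $\tilde O(m+n^{1+O(1/k^{1-\varepsilon})})$ | Theorem 2 |
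| Deletions | $(2k-1)(1+\varepsilon)$ | $\tilde O(mn^{1/k})$ | [ŁN22] |
| **Insertions** | $O(k^{1+\varepsilon})$ | $O(m\log k)+\tilde O(n^{1+1/k})$ | Theorem 1 |
| Insertions, deterministic | $\log^{O(1)}n$ | $O(m\log n\log\log n)+\tilde O(n)$ | [FNP23] |
| **Insertions** | $O(\log^{1+\varepsilon}n)$ | $O(m\log\log n)+\tilde O(n)$ | Theorem 1 |
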